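\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathcal{E}}
\newcommand\e{\varepsilon}
\newcommand\nor[2]{\left\|#1\right\|_{#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title{Generic growth of Sobolev norms for the critical Klein-Gordon equation on the 4-D sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing cubic Klein-Gordon equation on $S^4$, which is energy critical. For every $s\in(1,3/2)$ outside an at most countable set, we prove that the solutions with unbounded $H^s\times H^{s-1}$ norm form a dense $G_\delta$ subset of the phase space. The growth is produced by concentrating waves, which refocus at each half period and accumulate the effect of the Euclidean nonlinear interaction. A symplectic rigidity argument allows us to superpose these waves on a solution whose dynamics is unknown.
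\end{abstract}

\noindent{\bf AMS subject classifications.} 35L71, 35B40, 37K06, 58J45

\tableofcontents

\section*{Introduction}

This article concerns the large time behavior of the defocusing energy critical Klein-Gordon equation on the round sphere:
\begin{equation}\label{KG}
\left\{\begin{array}{l}
\partial_t^2u-\Delta u+m^2u+|u|^2u=0\quad\text{on }[0,+\infty)\times S^4,\\
(u(0),\partial_tu(0))\in\E^s:=H^s(S^4)\times H^{s-1}(S^4).
\end{array}\right.
\end{equation}
The unknown is complex valued and the mass $m>0$ is arbitrary. The conserved energy
\[
\frac12\int_{S^4}\left(|\partial_tu|^2+|\nabla u|^2+m^2|u|^2\right)+\frac14\int_{S^4}|u|^4
\]
bounds the norm in $\E^1$. For $s>1$, the norm in $\E^s$ can grow if energy moves to high frequencies. To given initial data we attach the quantity
\[
\mathcal N_s=\sup_{t\geq0}\nor{(u(t),\partial_tu(t))}{\E^s}\in[0,+\infty].
\]

J. Bourgain \cite{Bou00} asked whether a defocusing dispersive equation on a compact manifold, such as the cubic Schr\"odinger equation on $\mathbb T^2$, has orbits which are unbounded in a Sobolev space. Whether such growth is \emph{generic} is a further question, raised for instance in the introduction of \cite{CKSTT}. In that paper, Colliander, Keel, Staffilani, Takaoka and Tao obtained arbitrarily large finite growth on $\mathbb T^2$. Unbounded orbits were then found by Z. Hani \cite{Hani} for truncated nonlinearities and by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on $\R\times\mathbb T^2$. Very recently, X. Chen constructed unbounded orbits for the cubic half-wave equation \cite{Chen1} and for the cubic Schr\"odinger equation on $\mathbb T^2$ \cite{Chen2}. These results concern particular solutions. Genericity in the whole phase space was proved by P. G\'erard and S. Grellier \cite{GG} for the cubic Szeg\H{o} equation, by means of its complete integrability.

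For second order wave equations, Bourgain \cite{Bou96} obtained growth after replacing the Laplacian by a spectrally defined operator. Transfers of energy over finite times were established by F. Giuliani \cite{Giu} on the circle and by C. Kehle and G. Moschidis \cite{KM} on Schwarzschild-AdS spacetimes. We have not found in the literature a genericity theorem for a nonlinear wave equation, nor a single unbounded orbit of \eqref{KG}. Our main result provides both.

\begin{theorem}\label{thmmain}
Let $m>0$.
\begin{itemize}
\item[(i)] There is an at most countable set $D$ such that, for every $s\in(1,3/2)\setminus D$, the data with $\mathcal N_s=+\infty$ form a dense $G_\delta$ subset of $\E^s$.
\item[(ii)] Let $\mathcal O$ be a nonempty open subset of $\E^1$. For every $s\in(1,3/2)$, with at most one exception, $\mathcal O\cap\E^s$ contains data with $\mathcal N_s=+\infty$.
\end{itemize}
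\end{theorem}

For a global solution, $\mathcal N_s=+\infty$ means that the norm has infinite upper limit as $t\to+\infty$. Solutions of small energy are global (Lemma \ref{lmcauchy}), and the theorem applies in particular to them. For large energy, global existence comes from the argument of Shatah and Struwe \cite{SS}, extended to variable coefficients by Ibrahim and Majdoub \cite{IM}. Our proofs do not use this fact, since the supremum defining $\mathcal N_s$ may be taken over the maximal interval of existence.

We point out the limits of the statement. We expect $D$ to be empty, but we do not prove it. We obtain no rate of growth, and the proof does not cover $s\geq3/2$, real valued solutions, or the quintic equation on $S^3$.

\bigskip

As observed by Hani \cite{Hani}, Baire's theorem reduces genericity to showing that $\mathcal N_s$ is unbounded on every ball. This meets two difficulties:

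\smallskip
\noindent(a) One needs a mechanism of growth which is faster than the action of the surrounding solution on high frequencies.

\noindent(b) The mechanism takes a time which is a power of the frequency. Nothing is known about the surrounding solution, which may amplify errors exponentially during that time.

\smallskip
Our answer to (a) comes from the article \cite{Laurent} of C. Laurent on the control of the critical Klein-Gordon equation. Its profile decomposition, which builds on Bahouri-G\'erard \cite{BG} and S. Ibrahim \cite{Ibr}, rests on the following description. A concentrating wave on a manifold is linear away from its foci, and its profile is transformed by the Euclidean nonlinear dynamics each time it crosses a focus. In \cite{Laurent}, refocusing is an obstruction, which a geometric assumption keeps away. We use it as a source of growth. On the sphere, a wave of frequency $N$ and size $\e=N^{1-s}$ in $\E^1$ refocuses at each half period, and after $\e^{-2}$ passages its profile has changed by an amount of order one. This leads to the next result, in which no exponent is excluded. We write $\Omega=\sqrt{-\Delta+m^2}$.

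\begin{theorem}\label{thmpulse}
Let $1<s<3/2$ and $\delta,L>0$. There exist $T_0>0$, $0<\alpha<\beta$ and, for every large $N$, a global solution $p_N$ of \eqref{KG} and a time $0<T_N\leq T_0N^{2(s-1)}$ with the following properties. The initial data of $p_N$ are spectrally localized in $\{\alpha N\leq\Omega\leq\beta N\}$, and
\[
\nor{(p_N,\partial_tp_N)(0)}{\E^s}\leq\delta,\qquad
\nor{\mathbf 1_{[\alpha N,\beta N]}(\Omega)(p_N,\partial_tp_N)(T_N)}{\E^s}\geq L.
\]
\end{theorem}

The profile obeys a resonant equation on $\R^4$. We show that it contains, as a limit, the continuous resonant equation of \cite{FGH,BGHS} on $\R^3$. The latter contains a finite system on the frequency set of \cite{CKSTT}, through a logarithmic divergence of the kind used in \cite{HPTV}. In our setting the self-interaction term of \cite{CKSTT} cancels, and what remains is the Volterra lattice.

Let $\mathcal U_s$ be the open set of those points of $\E^s$ which have a neighborhood where $\mathcal N_s$ is bounded. Our answer to (b) is the following theorem, which quickly implies Theorem \ref{thmmain}.

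\begin{theorem}\label{thmtwo}
If $1<s<s'<3/2$, then $\mathcal U_s\cap\mathcal U_{s'}=\emptyset$.
\end{theorem}

In its proof, we do not show that the sum of $p_N$ and a given solution stays close to an exact solution. We compare the true flow with a flow where the two parts are decoupled, and we show that the two \emph{Hamiltonians} are close in the uniform norm. This information is invariant under symplectic conjugation, so exponential instability does not affect it. By the energy-capacity inequality of H. Hofer \cite{Hofer} (see also \cite{Vit,LM}), the two images of a ball must then intersect. Symplectic rigidity was first applied to Hamiltonian PDEs by S. Kuksin \cite{Kuk}, in the form of nonsqueezing. Since balls of $\E^s$ have zero capacity, we need a version of the inequality with several scales, which is Proposition \ref{proprigid}.

Section \ref{secprel} collects the estimates for the Cauchy problem and the properties of concentrating waves. Section \ref{secampl} proves Theorem \ref{thmpulse}. Section \ref{secrigid}, which is finite dimensional and can be read independently, contains the rigidity result. Theorems \ref{thmtwo} and \ref{thmmain} are proved in Section \ref{secorbits}.

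\subsection{Notation}

We set $F(u)=|u|^2u$, $P(u)=\frac14\int_{S^4}|u|^4$, $\sigma=s-1$ and $\sigma'=s'-1$. The norm of $H^r(S^4)$ is $\nor{\Omega^r\cdot}{L^2}$. We use the same letter for $u$ and for the pair $(u,\partial_tu)$, whose norm in $\E^r$ is written $\nor{u}{r}$. We put $\Pi_\lambda=\mathbf 1_{[0,\lambda]}(\Omega)$. On spherical harmonics of degree $k$, $\Omega$ equals
\begin{equation}\label{spectrum}
\omega_k=\sqrt{k(k+3)+m^2}=k+\tfrac32+O(1/k).
\end{equation}
Since harmonics are polynomials and $\omega_{3k}\leq3\omega_k$, we have
\begin{equation}\label{support}
(1-\Pi_\lambda)F(\Pi_{\lambda/4}u)=0.
\end{equation}
Euclidean Fourier transforms are unitary. In a product $\prod^*$ of three factors, the second one is conjugated.

\section{Preliminaries}\label{secprel}

\subsection{The Cauchy problem}

On an interval $I=[t_0,t_0+h]$ with $h\leq2\pi$, define
\[
\nor{u}{Y^r}=\nor{u(t_0)}{r}+\nor{(\partial_t^2+\Omega^2)u}{L^1(I,H^{r-1})}\ \geq\ \sup_I\nor{u(t)}{r}.
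\]
For $r\leq r'$, we have $\nor{\Pi_\lambda u}{Y^{r'}}\leq\lambda^{r'-r}\nor{u}{Y^r}$ and $\nor{(1-\Pi_\lambda)u}{Y^{r}}\leq\lambda^{r-r'}\nor{u}{Y^{r'}}$.

We use two classical linear estimates, see \cite{Kap,KT,Sogge}. The first is the dispersive estimate for times below the injectivity radius: for $\chi\in C_0^\infty(0,\infty)$,
\begin{equation}\label{disp}
\nor{e^{-it\Omega}\chi(\Omega/N)}{L^1\to L^\infty}\lesssim N^4\langle Nt\rangle^{-3/2},\qquad|t|\leq\pi/2.
\end{equation}
The second is the Strichartz estimate
\begin{equation}\label{stri}
\nor{u}{L^2L^8}+\nor{u}{L^3L^6}\lesssim\nor{u}{Y^1},
\end{equation}
whose analogue for free waves on $\R^4$ holds globally in time.

Here are three consequences. For $0\leq\theta<1/2$, the Sobolev embeddings of $W^{\theta,8}$ and $H^{1/2-\theta}$ give
\begin{equation}\label{bil}
\nor{uv}{L^2(I\times S^4)}\lesssim\nor{u}{Y^{1+\theta}}\nor{v}{Y^{1/2-\theta}}.
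\end{equation}
For $1/2\leq r\leq1$, multiplication by a function of $L^4$ maps $H^r$ to $H^{r-1}$, so that
\begin{equation}\label{tril}
\nor{u_1u_2u_3}{L^1H^{r-1}}\lesssim\nor{u_1}{L^2L^8}\nor{u_2}{L^2L^8}\nor{u_3}{Y^r}.
\end{equation}
For $1<r<3/2$, the fractional Leibniz rule and $H^r\subset W^{r-1,4}$ give \eqref{tril} with the right-hand side summed over the permutations of the indices. Finally, splitting $u$ at frequency $1/h$ and using $H^{3/2}\subset L^8$ for the low part, we get
\begin{equation}\label{short}
\nor{u}{L^2L^8}\lesssim h^{r-1}\nor{u}{Y^r},\qquad1<r<3/2.
\end{equation}

For $\lambda\in(0,\infty]$, the truncated equation is $(\partial_t^2+\Omega^2)u+\Pi_\lambda F(\Pi_\lambda u)=0$.

\begin{lemma}\label{lmcauchy}
(i) Let $1<r<3/2$. The truncated equations are locally well posed in $\E^r$, on a time interval depending only on the norm of the data. If the solutions of \eqref{KG} with data in a compact set $\mathcal C\subset\E^r$ exist on $[0,T]$, the truncated flows converge in $\E^r$ to the flow of \eqref{KG} as $\lambda\to\infty$, uniformly on $[0,T]\times\mathcal C$.

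(ii) If $\nor{u(0)}{1}\leq\e$ and $\nor{\tilde u(0)}{1}\leq\e$ with $\e$ small, the solutions of \eqref{KG} are global, and they are $O(\e)$ in $Y^1$ on every interval of length $2\pi$. For $1/2\leq r<3/2$,
\[
\nor{u(t)}{r}\leq Ce^{C\e^2t}\nor{u(0)}{r},\qquad
\nor{u(t)-\tilde u(t)}{1}\leq Ce^{C\e^2t}\nor{u(0)-\tilde u(0)}{1}.
\]
\end{lemma}

\begin{proof}
By \eqref{tril} and \eqref{short}, the map $u\mapsto\Pi_\lambda F(\Pi_\lambda u)$ is Lipschitz from bounded sets of $Y^r$ to $L^1H^{r-1}$, with constant $O(h^{2(r-1)})$ uniformly in $\lambda$. It converges to $F$ pointwise, hence uniformly on compact sets. The contraction principle, iterated finitely many times, gives (i).

For (ii), we contract in $Y^1$ on intervals of length $2\pi$, and conservation of energy keeps the norm in $\E^1$ of size $O(\e)$. On each interval, \eqref{tril} gives $\nor{u}{Y^r}\leq\nor{u(t_0)}{r}+C\e^2\nor{u}{Y^r}$, and the same inequality holds for $u-\tilde u$ with $r=1$. It remains to iterate.
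\end{proof}

In particular, $\mathcal N_s$ is lower semicontinuous on $\E^s$, and a solution with $\mathcal N_s<\infty$ exists for all positive times.

\subsection{Concentrating waves}

Fix normal coordinates $x$ around a point of $S^4$, and a cut-off $\Psi$ supported in the chart and equal to $1$ near the origin. For $f\in\dot H^1(\R^4)$ and $g\in L^2(\R^4)$, the concentrating data are
\[
J_Nf=\Psi(x)Nf(Nx),\qquad J_N'g=\Psi(x)N^2g(Nx).
\]
These maps are uniformly bounded with values in $H^1(S^4)$ and $L^2(S^4)$ respectively. We also define
\[
\mathcal W^\pm(f_1,f_2,f_3)=|D|^{-1}\int_\R e^{\pm it|D|}{\textstyle\prod^*}\big(e^{-it|D|}f_j\big)\,dt,\qquad\mathcal W^\pm(f)=\mathcal W^\pm(f,f,f).
\]
By the $L^3L^6$ estimate, $\mathcal W^\pm$ are bounded real-trilinear maps on $\dot H^1(\R^4)$. The next lemma is the first order part, in dimension four, of the description of concentrating waves given in \cite{Ibr,Laurent}.

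\begin{lemma}\label{lmconc}
The following properties hold as $N\to\infty$, uniformly for $f$ in a compact subset of $\dot H^1(\R^4)$, the remainders being measured in $H^1(S^4)$.

(i) $\nor{J_Nf}{H^1}\to\nor{f}{\dot H^1}$, and $\chi(\Omega/N)J_Nf=J_N\chi(|D|)f+o(1)$ for every bounded continuous $\chi$ on $[0,\infty)$.

(ii) For every sequence of integers $l=o(N)$,
\[
\int_{l\pi-\pi/2}^{l\pi+\pi/2}e^{\pm it\Omega}\Omega^{-1}F(e^{-it\Omega}J_Nf)\,dt=(\pm1)^lJ_N\mathcal W^\pm(f)+o(1).
\]
\end{lemma}

\begin{proof}
All the maps involved are uniformly Lipschitz on bounded sets. So we may fix $f$ and assume $\hat f\in C_0^\infty(\R^4\setminus0)$.

For $g\in\mathcal S(\R^4)$, a computation in coordinates gives $\nor{J_N'g}{L^2}\to\nor{g}{L^2}$ and $(1+\Omega^2/N^2)J_N'g=J_N'(1-\Delta)g+o(1)$ in $L^2$. Therefore
\begin{equation}\label{intertwine}
\chi(\Omega/N)J_N'g=J_N'\chi(|D|)g+o(1)\quad\text{in }L^2,\qquad g\in L^2(\R^4),
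\end{equation}
holds for $\chi(\lambda)=(1+\lambda^2)^{-1}$. By the Stone-Weierstrass theorem, it holds for all continuous $\chi$ vanishing at infinity. It extends to bounded continuous $\chi$, because the functions $\chi_0(|D|)g$ with $\chi_0$ compactly supported are dense. Applying \eqref{intertwine} to $\chi(\lambda)=\lambda/(1+\lambda^2)$ and $g=(1-\Delta)f$, we get $\Omega J_Nf=J_N'|D|f+o(1)$. This relation extends to $\dot H^1$ by density, and (i) follows.

Let $u(t)=e^{-it|D|}f$, and take $\chi\in C_0^\infty(0,\infty)$ with $\chi(|D|)f=f$. Consider
\[
d_N(t)=e^{-it\Omega}\chi(\Omega/N)J_Nf-J_Nu(Nt),\qquad|t|\leq\pi/2.
\]
By \eqref{disp} and its Euclidean analogue, $\nor{d_N(t)}{L^\infty}\lesssim N\langle Nt\rangle^{-3/2}$. By (i), $\nor{d_N(t'/N)}{L^4}$ is bounded and tends to zero for each $t'$. Since $\nor{d}{L^6}^3\leq\nor{d}{L^\infty}\nor{d}{L^4}^2$, dominated convergence gives $d_N\to0$ in $L^3L^6$. Together with \eqref{stri}, this yields
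\[
F(e^{-it\Omega}J_Nf)=NJ_N'F(u(Nt))+o(1)\quad\text{in }L^1([-\pi/2,\pi/2],L^2).
\]
We put $t=t'/N$ and use \eqref{intertwine} and dominated convergence. This proves (ii) for $l=0$.

Let $\iota$ be the composition with the antipodal map. It equals $(-1)^k$ on harmonics of degree $k$. By \eqref{spectrum}, $e^{-il\pi\Omega}-(i\iota)^l$ has norm $O(|l|/(cN))$ on $\{\Omega\geq cN\}$. Letting $c\to0$ and using (i), we obtain $e^{-il\pi\Omega}J_N\tilde f=(i\iota)^lJ_N\tilde f+o(1)$ for every $\tilde f\in\dot H^1$. The operator $i\iota$ commutes with $F$ and $\Omega$. Hence the integral in (ii) equals $(i\iota)^{l\mp l}J_N\mathcal W^\pm(f)+o(1)$, as claimed.
\end{proof}

\section{Amplification of concentrating waves}\label{secampl}

\subsection{The continuous resonant equation}

We begin with an auxiliary equation on $\R^3$:
\begin{equation}\label{CR}
i\partial_\tau g=\mathcal T(g,g,g),\qquad\mathcal T(g_1,g_2,g_3)=\int_\R I(t)\,dt,\qquad I(t)=e^{-it\Delta}{\textstyle\prod^*}\big(e^{it\Delta}g_j\big).
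\end{equation}
Let $\Sigma^k=H^k\cap\langle x\rangle^{-k}L^2$. In any dimension, Moser's product estimate, applied to $e^{it\Delta}g_j$ and to $e^{-i|x|^2/4t}e^{it\Delta}g_j$, gives
\begin{equation}\label{moser}
\nor{I(t)}{\Sigma^k}\lesssim\sum_i\nor{g_i}{\Sigma^k}\prod_{j\neq i}\nor{e^{it\Delta}g_j}{L^\infty}.
\end{equation}
On $\R^3$ we have $\nor{e^{it\Delta}g}{L^\infty}\lesssim\langle t\rangle^{-3/2}\nor{g}{\Sigma^3}$. So \eqref{CR} is an ordinary differential equation in $\Sigma^3$, and its solutions with Schwartz data remain in $\mathcal S$ as long as they exist.

\begin{prop}\label{propCR}
For $r>1$ and $L>0$, equation \eqref{CR} has a nonzero solution $g\in C^\infty([0,\tau_*],\mathcal S(\R^3))$ with $\nor{g(\tau_*)}{H^r}\geq L\nor{g(0)}{H^r}$.
\end{prop}

For $n_1,n_2,n_3\in\Z^2$, put $n=n_1-n_2+n_3$ and $\omega=|n_1|^2-|n_2|^2+|n_3|^2-|n|^2$. Define $d(n_1,n_2,n_3)$ to be $2$ if $n_1=n_2=n_3$, to be $1$ in the other cases where $\omega=0$, and to be $0$ if $\omega\neq0$. The finite dimensional dynamics behind Proposition \ref{propCR} is
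\begin{equation}\label{discrete}
i\dot c_n=\sum_{n_1-n_2+n_3=n}d(n_1,n_2,n_3)\,c_{n_1}\overline{c_{n_2}}c_{n_3},\qquad n\in\Z^2.
\end{equation}

\begin{lemma}\label{lmdiscrete}
For $r>1$ and $L>0$, there are a global solution of \eqref{discrete} supported in a finite set $\Lambda$ and a time $\tau_1>0$ such that
\[
\sum\langle n\rangle^{2r}|c_n(0)|^2=1,\qquad\sum\langle n\rangle^{2r}|c_n(\tau_1)|^2\geq L^2.
\]
\end{lemma}

\begin{proof}
Proposition 2.1 of \cite{CKSTT} provides a finite disjoint union $\Lambda=\Lambda_1\cup\dots\cup\Lambda_G\subset\Z^2\setminus\{0\}$ with the following properties.
\begin{itemize}
\item A nondegenerate rectangle with three vertices in $\Lambda$ has its fourth vertex in $\Lambda$. Two opposite vertices (the parents) then belong to some $\Lambda_j$, and the two others (the children) to $\Lambda_{j+1}$.
\item A point of $\Lambda_j$ is a parent in exactly one such rectangle if $j<G$, and a child in exactly one if $j>1$.
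\item For two indices $j_0<j_1$, the ratio $\sum_{\Lambda_{j_1}}|n|^{2r}/\sum_{\Lambda_{j_0}}|n|^{2r}$ exceeds any prescribed number.
\end{itemize}
In \eqref{discrete}, the terms with $n_1=n$ or $n_3=n$ add up to $2\mu c_n$, where $\mu=\sum|c_n|^2$ is conserved. The other terms correspond to nondegenerate rectangles. So the formula $c_n=e^{-2i\mu\tau}b_j$ for $n\in\Lambda_j$, with $c_n=0$ outside $\Lambda$, defines a solution when
\[
i\dot b_j=2\overline{b_j}\,(b_{j-1}^2+b_{j+1}^2),\qquad b_0=b_{G+1}=0.
\]
With $b_j=e^{-ij\pi/4}\sqrt{v_j}$, this becomes the Volterra lattice $\dot v_j=4v_j(v_{j-1}-v_{j+1})$. We normalize it by $\sum v_j=1$.

We claim that for $\e>0$ and $j_0\leq j\leq j_1$, there is a nonnegative solution supported in $\{j_0,\dots,j\}$ with $v_{j_0}(0)>1-\e$ and $v_j(\tau)>1-\e$ for some $\tau>0$. This is clear for $j=j_0$. To pass from $j$ to $j+1$, make $v_{j+1}(0)$ positive, by a perturbation so small that both inequalities persist. The sum $S=v_j+v_{j+1}$ satisfies $\dot S=4v_{j-1}v_j\geq0$, and $\dot v_{j+1}=4v_{j+1}(S-v_{j+1})$. Hence $v_{j+1}$ eventually exceeds $1-\e$, which proves the claim.

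We conclude by taking $j=j_1$ and $\e$ small, and by using the invariance $c\mapsto\rho\,c(\rho^2\tau)$.
\end{proof}

Write the points of $\R^3$ as $(x,y)\in\R\times\R^2$, and let $X$ be large. For $a=a(\xi,Y)\in\mathcal S(\R^3)$ and $n\in\Z^2$, put
\[
E_na(x,y)=e^{in\cdot y}(\mathcal F_\xi^{-1}a)(x,y/X).
\]
We use the norms
\[
|g|_*=\int_{\R^2}\nor{\mathcal F_yg(\cdot,\eta)}{\Sigma^1(\R)}d\eta,\qquad\nor{g}{X}=|g|_*+X^{-5}\nor{g}{\Sigma^3(\R^3)}.
\]
Note that $|g|_*\lesssim\nor{g}{\Sigma^3}$. Moreover $|E_na|_*$ and $X^{-4}\nor{E_na}{\Sigma^3}$ are bounded by a Schwartz seminorm of $a$, uniformly in $X$.

\begin{lemma}\label{lmlog}
We have $\nor{\mathcal T(g_1,g_2,g_3)}{X}\lesssim\log X\prod\nor{g_j}{X}$. As $X\to\infty$,
\[
\nor{\frac{\mathcal T(E_{n_1}a_1,E_{n_2}a_2,E_{n_3}a_3)}{\log X}-d(n_1,n_2,n_3)\,E_n(a_1\overline{a_2}a_3)}{X}\longrightarrow0,
\]
uniformly for $a_j$ in compact subsets of $\mathcal S$.
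\end{lemma}

\begin{proof}
In one dimension, $\nor{e^{it\partial_x^2}\varphi}{L^\infty}\lesssim\langle t\rangle^{-1/2}\nor{\varphi}{\Sigma^1}$. We combine this with the one dimensional case of \eqref{moser} and Minkowski's inequality in the frequencies $\eta_j$. We get
\[
\nor{e^{it\Delta}g}{L^\infty}\lesssim\langle t\rangle^{-1/2}|g|_*,\qquad|I(t)|_*\lesssim\langle t\rangle^{-1}\prod|g_j|_*.
\]
Using also \eqref{moser} and the decay estimate on $\R^3$, we deduce
\[
\nor{I(t)}{X}\lesssim\min\big(\langle t\rangle^{-1},X^{15}\langle t\rangle^{-3}\big)\prod\nor{g_j}{X}.
\]
This proves the first assertion and shows that the times $|t|\leq1$ and $|t|\geq X^8$ are negligible in the second. In the second assertion, the part $X^{-5}\nor{\cdot}{\Sigma^3}$ of the norm is $O(1/X)$, again by \eqref{moser}. So only $|\cdot|_*$ has to be considered.

By equicontinuity and density, we may assume $a_j=\hat\varphi_j(\xi)\psi_j(Y)$ with $\varphi_j\in\mathcal S(\R)$ and $\hat\psi_j\in C_0^\infty(\R^2)$. Then $I(t)=e^{-it\omega}e^{in\cdot y}A(t,x)B(t,y/X)$, where
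\begin{align*}
A(t)&=e^{-it\partial_x^2}{\textstyle\prod^*}\big(e^{it\partial_x^2}\varphi_j\big),\\
B(t)&=e^{-itX^{-2}\Delta}{\textstyle\prod^*}\big(e^{itX^{-2}\Delta}\psi_j\big)\big(Y-2(n_j-n)t/X\big).
\end{align*}
The formula $e^{it\partial_x^2}\varphi=(2it)^{-1/2}e^{ix^2/4t}\mathcal F(e^{ix^2/4t}\varphi)(x/2t)$ gives
\[
A(t)=\frac1{2|t|}\mathcal F^{-1}\big({\textstyle\prod^*}\hat\varphi_j\big)+O(t^{-2})\quad\text{in }\Sigma^1.
\]
The Fourier transform of $B(t)$ is supported in a fixed compact set, so its $L^1$ norm is controlled by $\nor{B(t)}{L^2}$, which is bounded. For fixed $\e>0$, we have the following uniform limits in $L^2$.
\begin{itemize}
\item If $n_1=n_2=n_3$, then $B(t)\to\prod^*\psi_j$ for $|t|\leq X^{2-\e}$. By dispersion, $B(t)\to0$ for $|t|\geq X^{2+\e}$.
\item Otherwise, $B(t)\to\prod^*\psi_j$ for $|t|\leq X^{1-\e}$, and $B(t)\to0$ for $|t|\geq X^{1+\e}$. Indeed, the centers of two of the factors are then at distance at least $|t|/X$, whereas $\|Ye^{itX^{-2}\Delta}\psi_j\|_{L^2}\lesssim1+|t|/X^2$.
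\end{itemize}
The intermediate times contribute $O(\e\log X)$. Finally, $\int_{1\leq|t|\leq X^\gamma}e^{-it\omega}\frac{dt}{2|t|}$ equals $\gamma\log X$ if $\omega=0$ and is bounded otherwise. We let $X\to\infty$ and then $\e\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propCR}]
Fix $\rho\in C_0^\infty(\R^3,[0,1])$ equal to $1$ on the unit ball, and let $c$ be given by Lemma \ref{lmdiscrete}. The functions $a_n(\tau)=\rho\,c_n(\rho^2\tau)$ solve \eqref{discrete} at every point $(\xi,Y)$. Put
\[
g_{app}(\tau)=\sum_{n\in\Lambda}E_na_n(\tau\log X),\qquad\tau_*=\tau_1/\log X.
\]
By Lemma \ref{lmlog} and Gronwall's lemma, the solution $g$ of \eqref{CR} with $g(0)=g_{app}(0)$ exists on $[0,\tau_*]$ for large $X$, and $\nor{g-g_{app}}{X}\to0$ on this interval.

For large $X$, we have $\nor{g(0)}{H^r}\leq CX$, where $C$ depends only on $\rho$ and $r$. Let $\pi_n$ be the Fourier projector on $\{|\eta-n|<1/2\}$. Then $|\pi_ng(\tau_*)-E_na_n(\tau_1)|_*\to0$, and $|\cdot|_*$ controls the norm of $L^\infty_yL^2_x$. Integrating over $|y|\leq X$, we obtain
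\[
\nor{\pi_ng(\tau_*)}{L^2}\geq X\big(|c_n(\tau_1)|-o(1)\big).
\]
Hence $\nor{g(\tau_*)}{H^r}\geq LX/C$ for large $X$. Since $L$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The profile equation}

Lemma \ref{lmconc} leads us to the equation
\begin{equation}\label{profile}
i\partial_\tau f=\mathcal W^+(f),\qquad f\in\dot H^1(\R^4).
\end{equation}

\begin{prop}\label{propprofile}
For $1<s<3/2$ and $L>0$, there exist a solution of \eqref{profile} on an interval $[0,\tau_0]$ and numbers $0<\alpha<\beta$ such that $\hat f(0)$ has compact support in $\{\alpha<|\zeta|<\beta\}$ and
\[
\nor{\mathbf 1_{(\alpha,\beta)}(|D|)f(\tau_0)}{\dot H^s}>L\nor{f(0)}{\dot H^s}.
\]
\end{prop}

\begin{proof}
It is enough to obtain $\nor{f(\tau_0)}{\dot H^s}>L\nor{f(0)}{\dot H^s}$. Indeed, this inequality remains true when the left-hand side is restricted to a large annulus. Truncating $\hat f(0)$ to a still larger annulus then lowers the right-hand side and changes $f(\tau_0)$ arbitrarily little in $\dot H^1$.

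\medskip
\noindent\textbullet\ \emph{Null coordinates.} Write the points of $\R^4$ as $(y,x)\in\R^3\times\R$, with dual variable $\zeta=(\eta,\xi)$. Put $a=(t+x)/2$, $b=(t-x)/2$ and $k=|\zeta|-\xi$. Then $|\zeta|=(k+|\eta|^2/k)/2$ and $d\zeta/|\zeta|=dk\,d\eta/k$. The wave $u=e^{-it|D|}f$ takes the form
\begin{equation}\label{null}
u=\int_0^\infty e^{-ika}e^{ib\Delta_y/k}\gamma(k)\,dk,\qquad
\nor{f}{\dot H^r}^2=2\pi\iint|\zeta|^{2r-1}k\,|\hat\gamma(k,\eta)|^2\,dk\,d\eta.
\end{equation}
For another wave $u'=e^{-it|D|}f'$, we have
\begin{equation}\label{dual}
\langle\mathcal W^+(f_1,f_2,f_3),f'\rangle_{\dot H^{1/2}}=\int_{\R^5}u_1\overline{u_2}u_3\overline{u'}.
\end{equation}
Since $dt\,dx=2\,da\,db$, equation \eqref{profile} reads
\begin{equation}\label{profilenull}
i\partial_\tau\gamma(k)=\frac2k\iint_{k_1-k_2+k_3=k}\mathcal T_{\mathbf k}\big(\gamma(k_1),\gamma(k_2),\gamma(k_3)\big)\,dk_1\,dk_2,
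\end{equation}
where $\mathcal T_{\mathbf k}(g_1,g_2,g_3)=\int_\R e^{-ib\Delta/k}\prod^*(e^{ib\Delta/k_j}g_j)\,db$.

Suppose that $|k_j-1|\leq1/4$ and $g_j\in\mathcal S$. The last integrand is $O(\langle b\rangle^{-3})$ in every Sobolev space, and its first derivatives in $\mathbf k=(k_1,k_2,k_3)$ are $O(\langle b\rangle^{-2})$. So, for a suitable Schwartz seminorm $\nor{\cdot}{\mathcal S}$,
\begin{equation}\label{lipk}
\nor{(\mathcal T_{\mathbf k}-\mathcal T)(g_1,g_2,g_3)}{H^2}\lesssim\max_j|k_j-1|\ \prod\nor{g_j}{\mathcal S}.
\end{equation}

\medskip
\noindent\textbullet\ \emph{An approximate solution.} Let $g$ be given by Proposition \ref{propCR}, with $r=2s-1$ and with $2L$ in place of $L$. Put $\tau_0=\tau_*/2$. Choose $\rho\in C_0^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$, and write
\[
G(\tau,A)=\rho(A)\,g\big(2\rho(A)^2\tau\big)=\int_\R e^{-i\nu A}\tilde G(\tau,\nu)\,d\nu.
\]
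Then $i\partial_\tau G=2\mathcal T(G,G,G)$, and $\tilde G$ is a Schwartz function of $(\nu,y)$. For a new large parameter $X$, let $f_{app}$ and $u_{app}$ correspond to
\[
\gamma_{app}(\tau,k)=\mathbf 1_{|k-1|\leq1/4}\,X\,\tilde G\big(\tau,X(k-1)\big).
\]
We insert $\gamma_{app}$ in \eqref{profilenull} and put $\nu_j=X(k_j-1)$. The equation would be exact with $2\mathcal T$ in place of $\frac2k\mathcal T_{\mathbf k}$ and without the cut-offs. By \eqref{lipk} and the bound $\mathbf 1_{|\nu|>X/4}\leq4|\nu|/X$, the error is $O(\langle X(k-1)\rangle^{-2})$ in $H^2(\R^3)$. It is supported in $1/4\leq k\leq7/4$. By \eqref{null}, with $\mathcal Z=\dot H^{1/2}\cap\dot H^{3/2}$,
\begin{equation}\label{residual}
\nor{i\partial_\tau f_{app}-\mathcal W^+(f_{app})}{\mathcal Z}\lesssim X^{-1/2}.
\end{equation}

\medskip
\noindent\textbullet\ \emph{Stability.} Let $[f]$ be the supremum of $\nor{uu'}{L^2(\R^5)}$ over $\nor{f'}{\dot H^{1/2}}\leq1$. The estimates in $L^2L^8$ and $L^\infty L^{8/3}$ give $[f]\lesssim\nor{f}{\dot H^1}\lesssim\nor{f}{\mathcal Z}$. Although $f_{app}$ is large in $\mathcal Z$, we claim that
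\begin{equation}\label{bracket}
[f_{app}]+[\,|D|f_{app}]\lesssim1.
\end{equation}
Indeed, the identity $ye^{ib\Delta}\varphi=e^{ib\Delta}(y\varphi)-2ib\,e^{ib\Delta}\nabla\varphi$ shows that $|e^{ib\Delta}\varphi|\lesssim|y|^{-1}\nor{\varphi}{\mathcal S}$. Thus $|u_{app}|+|\partial_tu_{app}|\lesssim|y|^{-1}$, uniformly in $X$. On the other hand, we have the smoothing estimate $\||y|^{-1}e^{ib\Delta}\varphi\|_{L^2(\R\times\R^3)}\lesssim\nor{\varphi}{L^2}$ of Kato and Yajima \cite{KY}. With Plancherel's theorem in $a$ and \eqref{null}, it gives $\||y|^{-1}u'\|_{L^2(\R^5)}\lesssim\nor{f'}{\dot H^{1/2}}$. This proves \eqref{bracket}.

By \eqref{dual}, $\nor{\mathcal W^+(f_1,f_2,f_3)}{\dot H^{1/2}}\leq[f_i][f_j]\nor{f_l}{\dot H^{1/2}}$ whenever $\{i,j,l\}=\{1,2,3\}$. Invariance under time translations gives the Leibniz rule
\[
|D|\mathcal W^+(f_1,f_2,f_3)=\mathcal W^+(|D|f_1,f_2,f_3)-\mathcal W^+(f_1,|D|f_2,f_3)+\mathcal W^+(f_1,f_2,|D|f_3).
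\]
We expand $\mathcal W^+(f_{app}+e)-\mathcal W^+(f_{app})$. In each term, we choose for $f_l$ the factor $|D|e$ if there is one, and a factor $e$ otherwise. By \eqref{bracket},
\[
\nor{\mathcal W^+(f_{app}+e)-\mathcal W^+(f_{app})}{\mathcal Z}\lesssim\nor{e}{\mathcal Z}+\nor{e}{\mathcal Z}^3.
\]
With \eqref{residual}, this shows that the solution $f$ with $f(0)=f_{app}(0)$ exists on $[0,\tau_0]$ for large $X$, and that $\nor{f-f_{app}}{\mathcal Z}\lesssim X^{-1/2}$.

By \eqref{null} and Plancherel's theorem, there is $c_s>0$ such that
\[
X^{-1}\nor{f(\tau)}{\dot H^s}^2\longrightarrow c_s\int\nor{G(\tau,A)}{H^{2s-1}}^2\,dA.
\]
This integral is at most $4\nor{g(0)}{H^{2s-1}}^2$ at $\tau=0$, and at least $2\nor{g(\tau_*)}{H^{2s-1}}^2$ at $\tau=\tau_0$. The proposition follows.
\end{proof}

\subsection{Iteration through the foci}

\begin{proof}[Proof of Theorem \ref{thmpulse}]
Let $f$ be given by Proposition \ref{propprofile}, with $2L/\delta$ in place of $L$. After the rescaling $f\mapsto\rho f(\rho^2\tau)$, we may assume $\sqrt2\nor{f(0)}{\dot H^s}=\delta/2$. Put $\e=N^{-\sigma}$ and $t_k=2\pi k-\pi/2$.

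For a solution $u$ of \eqref{KG}, let $u^\pm=\frac12(u\pm i\Omega^{-1}\partial_tu)$ and $f_k^\pm=e^{\pm it_k\Omega}u^\pm(t_k)$. Then $\nor{u(t_k)}{r}^2=2\|f_k^+\|_{H^r}^2+2\|f_k^-\|_{H^r}^2$, and
\begin{equation}\label{increment}
f_{k+1}^\pm-f_k^\pm=\mp\frac i2\int_{t_k}^{t_{k+1}}e^{\pm it\Omega}\Omega^{-1}F(u)\,dt.
\end{equation}
Choose a continuous $\chi$ supported in $[\alpha,\beta]$ with $\chi(|D|)f(0)=f(0)$. We define $u$ by $f_0^+=\e\chi(\Omega/N)J_Nf(0)$ and $f_0^-=0$. Lemma \ref{lmcauchy} (ii) applies to this solution. Put
\[
e_k=\nor{f_k^+-\e J_Nf(\e^2k)}{H^1}+\nor{f_k^-}{H^1},\qquad0\leq k\leq k_N:=\lfloor\tau_0\e^{-2}\rfloor.
\]
On $[t_k,t_{k+1}]$, we have $u=\e e^{-it\Omega}J_Nf(\e^2k)+O(e_k+\e^3)$ in $L^3L^6$. Since $\sigma<1/2$, we have $k_N=o(N)$, so Lemma \ref{lmconc} (ii) applies to the two halves of this interval, uniformly in $k$. For the sign $+$ the two contributions add up, and for the sign $-$ they cancel. Thus, up to an error $O(\e^2e_k)+o(\e^3)$, the right-hand side of \eqref{increment} equals $-i\e^3J_N\mathcal W^+(f(\e^2k))$ for the sign $+$ and zero for the sign $-$.

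Comparing with \eqref{profile}, we find $e_{k+1}\leq(1+C\e^2)e_k+o(\e^3)$. Since $e_0=o(\e)$, we get $e_{k_N}=o(\e)$. Lemma \ref{lmconc} (i) now gives $\nor{u(t_0)}{s}\to\delta/2$ and
\[
\liminf_{N\to\infty}\nor{\mathbf 1_{[\alpha N,\beta N]}(\Omega)u(t_{k_N})}{s}\geq\sqrt2\nor{\mathbf 1_{(\alpha,\beta)}(|D|)f(\tau_0)}{\dot H^s}>L.
\]
We take $p_N=u(t_0+\cdot)$ and $T_N=2\pi k_N$.
\end{proof}

\section{Symplectic rigidity at several scales}\label{secrigid}

\subsection{The cost of a Hamiltonian map}

Let $Z=Z_0\oplus\dots\oplus Z_J$, where each $Z_j=\R^{d_j}\times\R^{d_j}$ carries its standard Euclidean and symplectic structures. Write $Z_{\leq j}=Z_0\oplus\dots\oplus Z_j$. Fix positive weights with $\kappa_{j+1}\geq2\kappa_j$, and put $\nor{z}{\kappa}^2=\sum\kappa_j|z_j|^2$.

An \emph{elementary map of level $j$} is the time one map of a Hamiltonian $G\in C_0^\infty([0,1]\times Z_{\leq j})$, extended by the identity in the other variables. Its \emph{cost} is $\kappa_j\sup|G|$. A map has cost at most $c$ if it is a finite product of elementary maps whose costs add up to at most $c$. This property is preserved by inversion. It is also preserved by conjugation by any map of the form $\varphi^{(0)}\times\dots\times\varphi^{(J)}$, where $\varphi^{(j)}$ is a symplectic diffeomorphism of $Z_j$. No bound on the derivatives of the $\varphi^{(j)}$ is needed for this.

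\begin{lemma}\label{lmhomotopy}
Let $H+\tau E$, $0\leq\tau\leq1$, be smooth Hamiltonians on $Z_{\leq j}$ with complete flows $\phi_\tau^t$, and let $\mathcal C$ be compact. Assume that, for some $\e>0$,
\[
\Big|\int_0^hE(\phi_\tau^tz)\,dt\Big|\leq\e\qquad\text{for all }z\in\mathcal C,\ \tau\in[0,1].
\]
Then $\phi_1^h=\Xi\circ\phi_0^h$ on $\mathcal C$, for an elementary map $\Xi$ of level $j$ and cost at most $2\kappa_j\e$.
\end{lemma}

\begin{proof}
By variation of constants, the curve $\tau\mapsto\phi_\tau^hz$ is a trajectory of the Hamiltonian $G_\tau=\int_0^hE\circ\phi_\tau^{t-h}\,dt$. We have $|G|\leq\e$ on the compact set $\{(\tau,\phi_\tau^hz):z\in\mathcal C\}$. It suffices to multiply $G$ by a cut-off equal to $1$ near this set and supported in $\{|G|<2\e\}$.
\end{proof}

\subsection{The intersection property}

\begin{prop}\label{proprigid}
Let $\psi$ have cost at most $c$, with $c>0$, and let $z^*\in Z$. There is $z\in Z$ such that
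\[
\nor{z-z^*}{\kappa}^2+\nor{\psi(z)-z^*}{\kappa}^2\leq21\,c.
\]
\end{prop}

For $J=0$, this is the energy-capacity inequality with a non optimal constant. The proof uses the broken trajectories of M. Chaperon \cite{Chap}, a minimax value as in C. Viterbo \cite{Vit}, and the monotonicity argument of M. Struwe \cite{Struwe}.

\begin{proof}
After conjugation by a translation, we can assume $z^*=0$. Let $\e_j$ be the sum of the numbers $\sup|G|$ over the factors of $\psi$ of level at least $j$. The growth of the weights gives $\sum\kappa_j\e_j\leq2c$.

\medskip
\noindent\textbullet\ \emph{Generating functions.} We cut the Hamiltonian isotopies into short pieces and write $\psi=\psi_n\circ\dots\circ\psi_1$. Each $\psi_i$ has a generating function $S_i$:
\[
\psi_i(q,p)=(q',p')\iff q'=q+\partial_{p'}S_i(q,p'),\quad p=p'+\partial_qS_i(q,p').
\]
If $\psi_i$ has level $j(i)$, then $S_i\in C_0^\infty(Z_{\leq j(i)})$. The Hamilton-Jacobi equation $\partial_tS=G_t(q+\partial_{p'}S,p')$ shows that $\sum_{j(i)\geq j}\sup|S_i|\leq\e_j$.

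For $\theta\in[0,\frac12]^{J+1}$ and $x=(q_1,\dots,q_n,p_2,\dots,p_{n+1})\in\mathcal X:=Z^n$, put
\begin{align*}
Q_\theta(x)&=\sum_{i=1}^{n-1}p_{i+1}\cdot(q_i-q_{i+1})+p_{n+1}\cdot q_n+\frac12\sum_{j=0}^J\theta_j\big(|q_{1,j}|^2+|p_{n+1,j}|^2\big),\\
\mathcal A_\theta(x)&=Q_\theta(x)+\sum_{i=1}^nS_i(q_i,p_{i+1}),
\end{align*}
where the second index $j$ denotes the component in $Z_j$. The critical points of $\mathcal A_\theta$ correspond to the sequences $(q_{i+1},p_{i+1})=\psi_i(q_i,p_i)$ which satisfy
\[
p_{1,j}=-\theta_jq_{1,j},\qquad q_{n+1,j}=-\theta_jp_{n+1,j}.
\]
Let $B(x)=\frac12\sum\kappa_j(|q_{1,j}|^2+|p_{n+1,j}|^2)$, so that $\mathcal A_{\theta+t\kappa}=\mathcal A_\theta+tB$. At a critical point, $z=(q_1,p_1)$ satisfies $\nor{z}{\kappa}^2+\nor{\psi(z)}{\kappa}^2\leq\frac52B(x)$. It is therefore enough to find, for some $\theta$, a critical point with $B\leq42c/5$.

\medskip
\noindent\textbullet\ \emph{The minimax value.} Since $\theta_j^2\neq1$, the above description of the critical points, applied with $S_i=0$, shows that $Q_\theta$ is nondegenerate. So its index does not depend on $\theta$. Moreover $|\nabla\mathcal A_\theta(x)|\to\infty$ as $|x|\to\infty$. Let $\mathcal X_-$ be the negative space of $Q_{(1/2,\dots,1/2)}$ and $\mathcal X_+$ the positive space of $Q_0$. By monotonicity in $\theta$, every $Q_\theta$ is negative definite on $\mathcal X_-$ and positive definite on $\mathcal X_+$. Hence $\mathcal X=\mathcal X_-\oplus\mathcal X_+$.

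Let $\Gamma$ be the set of continuous maps $\mathcal X_-\to\mathcal X$ which coincide with the inclusion outside a compact set, and define
\[
V(\theta)=\inf_{\gamma\in\Gamma}\max\,\mathcal A_\theta\circ\gamma.
\]
By degree theory, the image of each $\gamma$ meets $\mathcal X_+$. So $V$ is bounded below, and $V(\theta)$ is a critical value of $\mathcal A_\theta$, as in the saddle point theorem \cite{Rab}.

The function $V$ is Lipschitz. To see this, write $x=x_-+x_+$, with $x_-\in\mathcal X_-$ and $x_+$ in the $Q_\theta$-orthogonal complement of $\mathcal X_-$, where $Q_\theta$ is positive definite. The $\nabla S_i$ are bounded. So the radial retraction of $x_+$ onto a ball, of large radius independent of $\theta$, does not increase $\mathcal A_\theta$. Thus $V(\theta)$ can be computed with maps $\gamma$ on which $x_+$ lies in this ball. On the image of such a map, the maximum of any $\mathcal A_{\theta'}$ is attained in a fixed bounded set. This gives $V(\theta')\leq V(\theta)+C|\theta'-\theta|$.

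\medskip
\noindent\textbullet\ \emph{Dependence on $\theta_j$.} Let $V_j$ be the minimax value obtained after deleting the $S_i$ of level at least $j$. Then $|V-V_j|\leq\e_j$. In the modified function, the variables of level at least $j$ occur only through a nondegenerate quadratic form, decoupled from the other variables. So its set of critical values does not depend on $\theta_j$. This set has measure zero by Sard's theorem, and $V_j$ is continuous. Hence $V_j$ does not depend on $\theta_j$.

It follows that the mean value of $\partial_{\theta_j}V$ on the cube is at most $4\e_j$. So there is an interior point $\theta$ where $V$ is differentiable and
\[
\kappa\cdot\nabla V(\theta)\leq4\sum\kappa_j\e_j\leq8c.
\]

\medskip
\noindent\textbullet\ \emph{Conclusion.} Suppose that, for this $\theta$, the closed set $\{B\leq42c/5\}$ contains no critical point. Then $|\nabla\mathcal A_\theta|$ has a positive lower bound on it. For small $t>0$, choose $\gamma_t\in\Gamma$ with $\max\mathcal A_{\theta+t\kappa}\circ\gamma_t\leq V(\theta+t\kappa)+t^2$. On the image of $\gamma_t$, we have $\mathcal A_\theta\leq V(\theta)+O(t)$, and
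\begin{equation}\label{high}
\mathcal A_\theta(x)\geq V(\theta)-t^2\ \Longrightarrow\ B(x)\leq8c+o(1).
\end{equation}
We deform $\gamma_t$, during a small time independent of $t$, by the field $-\nabla\mathcal A_\theta/\langle\nabla\mathcal A_\theta\rangle$ multiplied by a cut-off. The cut-off equals $1$ where $\mathcal A_\theta\geq V(\theta)-1$ and $0$ where $\mathcal A_\theta\leq V(\theta)-2$. Since $\sqrt B$ is Lipschitz, the points concerned by \eqref{high} stay in $\{B\leq42c/5\}$. So $\mathcal A_\theta$ decreases at these points by an amount independent of $t$. At the other points, $\mathcal A_\theta$ stays below $V(\theta)-t^2$. For small $t$, we obtain an element of $\Gamma$ on which $\max\mathcal A_\theta<V(\theta)$. This is a contradiction.
\end{proof}

\section{Unbounded orbits}\label{secorbits}

\subsection{Incompatibility of two bounds}

We now prove Theorem \ref{thmtwo}, by contradiction. The set $\mathcal U_s\cap\mathcal U_{s'}$ is open in $\E^{s'}$. If it is not empty, it contains a point $u_*$ which is a finite sum of spherical harmonics. There are then $\delta\in(0,1]$ and $K>0$ such that, for solutions of \eqref{KG} and all $t\geq0$,
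\begin{equation}\label{hyp}
\begin{aligned}
\nor{u(0)-u_*}{s}\leq2\delta\ &\Longrightarrow\ \nor{u(t)}{s}\leq K,\\
\nor{v(0)-u_*}{s'}\leq\delta\ &\Longrightarrow\ \nor{v(t)}{s'}\leq K.
\end{aligned}
\end{equation}
Let $p_N$ and $T=T_N$ be given by Theorem \ref{thmpulse} with $L=K+4$. We will choose three large parameters, first $R\geq\max(1,\beta)$, then $N$, then $J$. The constants $C$, $C_1$ and $h_0$ below depend on none of them, while $C_R$ may depend on $R$.

\subsubsection{The doubled system}

Define $W$, $\lambda_j$, $\mu_j$, $M$ and $\kappa_j$ by
\[
W=(RN)^{2s-1},\qquad\lambda_j^{2s-1}=\mu_j^{2s'-1}=2^jW,\qquad M=\mu_0,\qquad\kappa_j=(j+1)2^jW.
\]
Thus $\lambda_0=RN$ and $M=(RN)^{(1+2\sigma)/(1+2\sigma')}$. Since $\sigma'>\sigma$, for fixed $R$ and $N\to\infty$ we have
\begin{equation}\label{scales}
M\to\infty,\qquad M=o(N),\qquad M^{-\sigma'}=o(N^{-\sigma}).
\end{equation}

We work with pairs $z=(u,y)$ of Cauchy data. On each factor, $(\Omega^{1/2}u,\Omega^{-1/2}\partial_tu)$ are canonical coordinates, and the corresponding Euclidean norm is $\nor{\cdot}{1/2}$. Let $Z_{\leq j}$ be the range of $\Pi_{\lambda_j}\times\Pi_{\mu_j}$. Put $Z_0=Z_{\leq0}$, and let $Z_j$ be the orthogonal complement of $Z_{\leq j-1}$ in $Z_{\leq j}$. Then
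\begin{equation}\label{norms}
\nor{u}{s}^2+\nor{y}{s'}^2\leq\nor{z}{\kappa}^2,\qquad W\big(\nor{u}{1/2}^2+\nor{y}{1/2}^2\big)\leq\nor{z}{\kappa}^2.
\end{equation}
Let $\Theta$ be the involution which exchanges the low frequencies of the two components:
\[
\Theta(u,y)=(w,v),\qquad w=\Pi_My+(1-\Pi_M)u,\qquad v=\Pi_Mu+(1-\Pi_M)y.
\]
It is a symplectic isometry of $Z_0$ and the identity on the other $Z_j$. For large $N$, the point $z^*=(u_*+p_N(0),0)$ belongs to $Z_0$, and $\Theta z^*=(p_N(0),u_*)$. So $\Theta$ separates the concentrating wave from the surrounding solution.

Let $A=\{z:\nor{z-z^*}{\kappa}\leq\delta\}$. Because of the factor $j+1$ in the weights, $A$ and $\Theta A$ are compact in $\E^s\times\E^{s'}$. Take $z=(u,y)\in A$ and $(w,v)=\Theta z$, and let these four data evolve by \eqref{KG}. The solutions $u$ and $v$ obey \eqref{hyp}. By \eqref{norms} and interpolation,
\[
\nor{y(0)}{1}\leq M^{-\sigma'}\leq N^{-\sigma},\qquad\nor{w(0)-p_N(0)}{r}\leq(RN)^{r-s}\quad(1/2\leq r\leq s).
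\]
Since $T\leq T_0N^{2\sigma}$, Lemma \ref{lmcauchy} (ii) gives, on $[0,T]$,
\[
\nor{y}{s'}+\nor{w}{s}+N^{s-1/2}\nor{w}{1/2}\leq C,\qquad\nor{w-p_N}{1}\leq C(RN)^{-\sigma}.
\]
In particular, $\nor{(1-\Pi_M)w(T)}{s}\geq L-CR^{-\sigma}\geq K+3$ for large $R$.

Let $\varphi_j^t$ be the flow on $Z=Z_{\leq J}$ of the Hamiltonian
\[
\tfrac12\nor{u}{1}^2+\tfrac12\nor{y}{1}^2+P_j(z),\qquad P_j(z)=P(\Pi_{\lambda_j}u)+P(\Pi_{\mu_j}y).
\]
For a suitable constant $C_1$, put
\begin{align*}
\mathcal C&=\{(u,y)\in Z:\nor{u}{s}+\nor{y}{s'}\leq C_1\},\\
\mathcal C'&=\{(w,v)\in\mathcal C:\nor{w}{1/2}\leq C_1N^{1/2-s}\}.
\end{align*}
By Lemma \ref{lmcauchy} (i), if $J$ is large enough, the following holds for every $z\in A\cap Z$:
\begin{itemize}
\item[(A)] $\varphi_J^tz\in\mathcal C$ for $0\leq t\leq T$, and the first component $u$ of $\varphi_J^Tz$ satisfies $\nor{u}{s}\leq K+1$.
\item[(B)] $\varphi_J^t\Theta z\in\mathcal C'$ for $0\leq t\leq T$, and the first component $w$ of $\varphi_J^T\Theta z$ satisfies $\nor{(1-\Pi_M)w}{s}\geq K+2$.
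\end{itemize}
Since $\Theta$ does not change the frequencies above $M$, we conclude that
\begin{equation}\label{disjoint}
\varphi_J^T(A\cap Z)\ \cap\ \Theta\varphi_J^T\Theta(A\cap Z)=\emptyset.
\end{equation}

\subsubsection{Comparison of the Hamiltonians}

We compare the two flows in \eqref{disjoint} with $\varphi_0^t$ on short time intervals. All the Hamiltonians below are proper, so their flows are complete.

\begin{lemma}\label{lmcost}
There is $h_0>0$ such that, for $0<h\leq h_0$, the following holds.

(i) $\varphi_J^h=\Xi\circ\varphi_0^h$ on $\mathcal C$, where $\Xi$ has cost at most $C\big((RN)^{-2\sigma}+M^{-2\sigma'}\big)$.

(ii) $\Theta\varphi_0^h\Theta=\Xi_0\circ\varphi_0^h$ on $\Theta\mathcal C'$, where $\Xi_0$ has cost at most $C_RM^{-\sigma'}N^{-\sigma}$.
\end{lemma}

\begin{proof}
(i) We first show that, for $\lambda'\geq\lambda$,
\begin{equation}\label{tail}
\Big|\int_0^h\big(P(\Pi_{\lambda'}u)-P(\Pi_\lambda u)\big)\,dt\Big|\lesssim\lambda^{-1-4\sigma}\nor{u}{Y^s}^4.
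\end{equation}
Write $\Pi_{\lambda'}u=u_0+u_1$ with $u_0=\Pi_{\lambda/4}u$, and expand $P(u_0+u_1)$. By \eqref{support}, the terms of degree at most one in $u_1$ do not depend on $\lambda'\geq\lambda$. By \eqref{bil}, the time integral of the other terms is bounded by
\[
C\big(\nor{u_0u_1}{L^2}^2+\nor{u_1^2}{L^2}^2\big)\lesssim\nor{u}{Y^s}^2\nor{u_1}{Y^{1/2-\sigma}}^2\lesssim\lambda^{-1-4\sigma}\nor{u}{Y^s}^4.
\]
This proves \eqref{tail}. The same estimate holds with $s'$ and $\sigma'$.

Let $1\leq j\leq J$, and consider on $Z_{\leq j}$ the Hamiltonians with potential $(1-\tau)P_{j-1}+\tau P_j$. By \eqref{tril} and \eqref{short}, their trajectories starting in $\mathcal C\cap Z_{\leq j}$ are bounded by $2C_1$ in $Y^s\times Y^{s'}$ on $[0,h_0]$, for small $h_0$. Lemma \ref{lmhomotopy} and \eqref{tail} give an elementary map $\Xi_j$ of level $j$ such that $\varphi_j^h=\Xi_j\circ\varphi_{j-1}^h$ on $\mathcal C\cap Z_{\leq j}$. Its cost is at most
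\[
C\kappa_j\big(\lambda_{j-1}^{-1-4\sigma}+\mu_{j-1}^{-1-4\sigma'}\big)=2C(j+1)\big(\lambda_{j-1}^{-2\sigma}+\mu_{j-1}^{-2\sigma'}\big).
\]
The identity holds on all of $\mathcal C$, because both flows act by the same linear map on the higher levels. We take $\Xi=\Xi_J\circ\dots\circ\Xi_1$ and sum the costs.

\medskip
(ii) In the same way, it is enough to work on $Z_0$. Write $z=(a+b,c)$, where $a$ and $c$ have frequencies at most $M$, and $b$ has frequencies in $(M,\lambda_0]$. Then $\Theta z=(c+b,a)$, and
\[
E:=P_0\circ\Theta-P_0=\big[P(c+b)-P(c)-P(b)\big]-\big[P(a+b)-P(a)-P(b)\big].
\]
Consider a trajectory for the potential $P_0+\tau E$ which starts in $\Theta\mathcal C'\cap Z_0$. The source terms in the equations for $a$, $b$, $c$ are combinations, with bounded coefficients, of spectral projections of $F(a+b)$, $F(c+b)$, $F(a)$ and $F(c)$. As above, $a$, $b$, $c$ are bounded by $C$ in $Y^s$ on $[0,h_0]$, hence by $Ch_0^\sigma$ in $L^2L^8$.

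We need a bound for the finer quantity
\[
\mathcal Q=\nor{a}{Y^{s'}}+\nor{c}{Y^{s'}}+W^{1/2}\nor{b}{Y^{1/2}},\qquad\text{where }W^{1/2}=M^{s'-1/2}.
\]
By the definition of $\mathcal C'$, the initial data contribute at most $CR^{s-1/2}$ to $\mathcal Q$. By \eqref{tril}, a monomial of the source terms without a factor $b$ is $O(h_0^{2\sigma}\mathcal Q)$ in $L^1H^{s'-1}$. A monomial with a factor $b$ is $O(h_0^{2\sigma}W^{-1/2}\mathcal Q)$ in $L^1H^{-1/2}$. Moreover
\[
\nor{\Pi_M}{H^{-1/2}\to H^{s'-1}}\leq W^{1/2},\qquad\nor{1-\Pi_M}{H^{s'-1}\to H^{-1/2}}\leq W^{-1/2}.
\]
Hence $\mathcal Q\leq CR^{s-1/2}+Ch_0^{2\sigma}\mathcal Q$. So $\mathcal Q\leq C_R$, provided that $h_0$ is small, independently of $R$.

Let $a_1=(1-\Pi_{M/4})a$, and let $a'$ denote either $a$ or $\Pi_{M/4}a$. Estimate \eqref{bil}, with $\theta=\sigma'$ and then $\theta=0$, gives
\begin{align*}
\nor{a'b}{L^2}+\nor{a'a_1}{L^2}&\leq C_RM^{-\sigma'}W^{-1/2},\\
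\nor{b^2}{L^2}&\lesssim\lambda_0^{1/2}\nor{b}{Y^{1/2}}^2\leq C_RN^{-\sigma}W^{-1/2}.
\end{align*}
The expression $P(a+b)-P(a)-P(b)$ consists of terms of types $ab^3$, $a^2b^2$ and $a^3b$. By \eqref{support}, those of the last type can be rewritten with one factor $a_1$ and two factors of the form $a'$. The Cauchy-Schwarz inequality and \eqref{scales} bound the time integral of each term by $C_RW^{-1}M^{-\sigma'}N^{-\sigma}$. The same argument applies with $c$ in place of $a$. Since $\kappa_0=W$, Lemma \ref{lmhomotopy} gives the result.
\end{proof}

\subsubsection{End of the proof of Theorem \ref{thmtwo}}

Let $n=\lceil T/h_0\rceil\leq CN^{2\sigma}$, $h=T/n$ and $\varphi=\varphi_0^h$. Put $\Xi'=\Theta\,\Xi\,\Theta\circ\Xi_0$. By Lemma \ref{lmcost}, we have $\varphi_J^h=\Xi\varphi$ on $\mathcal C$ and $\Theta\varphi_J^h\Theta=\Xi'\varphi$ on $\Theta\mathcal C'$. Properties (A) and (B) allow us to iterate these identities, so that
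\[
\varphi_J^T=(\Xi\varphi)^n\qquad\text{and}\qquad\Theta\varphi_J^T\Theta=(\Xi'\varphi)^n\qquad\text{on }A\cap Z.
\]
The map $\psi=(\Xi'\varphi)^{-n}(\Xi\varphi)^n$ is a product of $n$ conjugates of $\Xi$ and $n$ conjugates of $(\Xi')^{-1}$ by powers of $\varphi$. Both $\varphi$ and $\Theta$ are products of symplectic diffeomorphisms of the spaces $Z_j$. By Lemma \ref{lmcost} and \eqref{scales}, the cost of $\psi$ is therefore at most
\[
CR^{-2\sigma}+C_RN^{\sigma}M^{-\sigma'}.
\]
We fix $R$, and then $N$, so large that this is smaller than $\delta^2/21$. Finally, we fix $J$ so that (A) and (B) hold. Proposition \ref{proprigid} gives $z\in A\cap Z$ with $\psi(z)\in A\cap Z$. For this point,
\[
\varphi_J^T(z)=(\Xi\varphi)^n(z)=(\Xi'\varphi)^n(\psi(z))=\Theta\varphi_J^T\Theta(\psi(z)).
\]
This contradicts \eqref{disjoint}, and Theorem \ref{thmtwo} is proved.\qed

\subsection{Genericity}

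\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $D$ be the set of $s\in(1,3/2)$ such that $\mathcal U_s\neq\emptyset$. Choose a countable set of finite sums of spherical harmonics which is dense in every $\E^s$. Each nonempty $\mathcal U_s$ contains one of its points, and these sets are pairwise disjoint by Theorem \ref{thmtwo}. So $D$ is at most countable. If $s\notin D$, the closed sets $\{\mathcal N_s\leq K\}$, $K\in\mathbb N$, have empty interior. Baire's theorem gives (i).

For (ii), suppose that $\mathcal N_s$ is finite on $\mathcal O\cap\E^s$ and that $\mathcal N_{s'}$ is finite on $\mathcal O\cap\E^{s'}$, with $s<s'$. By Baire's theorem in $\E^s$, the open set $\mathcal O\cap\mathcal U_s$ is not empty. Then $\mathcal O\cap\mathcal U_s\cap\E^{s'}$ is a nonempty open subset of $\E^{s'}$ on which $\mathcal N_{s'}$ is finite. By Baire's theorem in $\E^{s'}$, it meets $\mathcal U_{s'}$. This contradicts Theorem \ref{thmtwo}.
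\end{proof}

\end{document}
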